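\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\hM}{\hat{\mathbb{M}}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\dist}{dist}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\title{Analytic pseudo-rotations displaying weak mixing or emergence\\ on toric manifolds}
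\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every closed toric symplectic manifold of dimension $2d$, as well as the closed ball of $\C^d$ and the cylinder, carries a weakly mixing analytic pseudo-rotation. On the sphere, the disk and the cylinder it has exactly three ergodic measures. We also obtain analytic pseudo-rotations whose local emergence has maximal upper order $2d$ and lower order at least $d$, which answers a question of Berger. Both results come from an extension of Berger's Approximation by Conjugacy principle to every dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

A \emph{pseudo-rotation} is a symplectomorphism with finitely many periodic points. The main source of examples is the Approximation by Conjugacy (AbC) method of Anosov and Katok \cite{AK70}, in which a map is obtained as a limit of conjugates of periodic rotations. In the smooth category the method is very flexible. On the disk it gives weak mixing \cite{AK70,FS05}, or exactly three ergodic measures \cite{FK04}. On every closed toric manifold, Le Roux and Seyfaddini \cite{LRS22} used it to build smooth Hamiltonian pseudo-rotations whose ergodic measures are the volume and the Dirac masses at the fixed points.

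The analytic category is harder, since each new conjugacy may reduce the complex domain on which the dynamics is defined \cite[\S 7.1]{FK04}. This was first overcome on odd-dimensional spheres \cite{FK14} and on tori \cite{BK19}. Berger then treated the cylinder \cite{Ber22}, and proved an \emph{AbC Principle} which turns a large class of constructions on the cylinder, the sphere and the disk into analytic ones \cite{Ber24}. With this principle, Delaporte \cite{Del25} obtained analytic pseudo-rotations of the sphere and the disk which are ergodic, and others whose local emergence has maximal upper order. He later refined the principle to reach exactly three ergodic measures \cite{Del26}. These works of Berger and Delaporte concern surfaces only.

In this article $\M$ is a closed toric symplectic manifold, the closed unit ball of $\C^d$, or the cylinder. Its dimension is $2d$, and $Z\subset\M$ is the preimage by the moment map of the boundary of the moment polytope.

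\begin{mainthm}\label{thm:A}
There is an analytic pseudo-rotation $F$ of $\M$ which is weakly mixing for the volume. Moreover, there is a smooth symplectomorphism $\psi$ such that every ergodic probability measure of $F$ other than the volume is supported by $\psi(Z)$. On the sphere, the disk and the cylinder, $F$ has exactly three ergodic measures.
\end{mainthm}

To our knowledge, no analytic ergodic pseudo-rotation was known on $\C P^d$ or on the ball for $d\ge2$. For $d=1$ the theorem adds weak mixing to the results of \cite{Del25,Del26}. One cannot ask for mixing there, since analytic pseudo-rotations of the disk and the sphere are never topologically mixing \cite{AFLXZ}. For $d\ge 2$ our map has infinitely many ergodic measures on $\psi(Z)$, so we do not recover the minimal number of \cite{LRS22}.

The examples of high local emergence in \cite{Ber22,Del25} (see also the survey \cite{Ber26}) are controlled only along a sparse sequence of scales. Berger asks in \cite[\S1.2]{Ber22} whether a smooth conservative map can have a positive \emph{lower} order of local emergence. The answer is yes, even for analytic pseudo-rotations.

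\begin{mainthm}\label{thm:B}
There is an analytic pseudo-rotation $F$ of $\M$ whose orders of local emergence satisfy
\[\overline{O}\mathcal E_{loc}(F)=2d\qquad\text{and}\qquad \underline{O}\mathcal E_{loc}(F)\ge d .\]
\end{mainthm}

The value $2d$ is maximal. We do not know whether the lower order of a pseudo-rotation can exceed $d$. In both theorems $F$ has as many periodic points as the torus action has fixed points, and $F$ is Hamiltonian if $\M$ is closed.

In Section \ref{sec:abc} we state an AbC Principle on $\M$ and deduce both theorems from the existence of two smooth schemes. These schemes are built in Sections \ref{sec:wm} and \ref{sec:em}.

The Principle is proved in Section \ref{sec:proof}. We follow Berger's strategy \cite{Ber22,Ber24}: approximate each conjugacy by an entire map, cut this map off near $Z$, and absorb the error in a deformation of the complex structure. Two points let us go further. First, we localize with a single polynomial $s$ of the actions, which vanishes on all the facets of the polytope. This reduces the localization to one complex variable, whatever the dimension. Second, we use Mergelyan's theorem in place of Runge's, so that the conjugacies are approximated in the $C^\infty$ topology on the whole of $\M$. The uncontrolled regions of \cite{Ber24,Del26} then disappear.

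\section*{Notation}
\addcontentsline{toc}{section}{Notation}

\paragraph{Manifolds and spaces.}
Let $\T^d=\R^d/\Z^d$ and $\T[q]=q^{-1}\Z^d/\Z^d$. Closed toric manifolds are connected and carry the analytic structure of Delzant's construction \cite{Dz88}. The cylinder is $\T\times[-1,1]$. We write $\Omega$ for the symplectic form, $(R_\alpha)_{\alpha\in\T^d}$ for the torus action, and $y:\M\to P\subset\R^d$ for the moment map onto the polytope $P$. For $U\subset P$ we put $\M_U=y^{-1}(U)$. Action-angle coordinates identify $\M\setminus Z$ with $\T^d\times\inter P$, so that $\Omega=\sum dy_k\wedge d\theta_k$ and $R_\alpha(\theta,y)=(\theta+\alpha,y)$. Hamilton's equations are $\dot\theta=\partial_yH$, $\dot y=-\partial_\theta H$.

Let $\mu_y$ be the $\T^d$-invariant probability measure on the orbit $\M_{\{y\}}$. The normalized volume is $\Leb=\int_P\mu_y\,dy$, where $dy$ is the Lebesgue measure normalized by $|P|=1$. The normalized restriction of $\Leb$ to $\M_U$ is $\Leb_U$. We use the following groups.
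\begin{itemize}
\item $\Symp_\star(\M)$ consists of the smooth symplectomorphisms equal to the identity near $Z$. It is endowed with the $C^\infty$ topology of $\M$.
\item For $U\subset\inter P$ open, $\Ham_q(U)$ consists of the time-one maps of the smooth, time-dependent, $\T[q]$-invariant Hamiltonians compactly supported in $\M_U$. We put $\Ham_q=\Ham_q(\inter P)$.
\end{itemize}

\paragraph{Kantorovich distance.}
We fix a $\T^d$-invariant Riemannian metric on $\M$ of diameter at most $1$, and use the sum distance on $\M\times\M$. For a signed measure $\nu$ of total mass zero, $\|\nu\|$ is the supremum of $\int\phi\,d\nu$ over the $1$-Lipschitz functions $\phi$. The distance $d_K(\nu,\nu')=\|\nu-\nu'\|$ induces the weak-$\star$ topology on the set $\mathcal M(\M)$ of probability measures. We will freely use the inequalities
\[d_K(h_*\nu,h_*\nu')\le \mathrm{Lip}(h)\,d_K(\nu,\nu'),\qquad d_K(h_*\nu,h'_*\nu)\le d_{C^0}(h,h'),\]
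and the convexity of the distance to a convex set of measures.

\paragraph{Emergence.}
For a symplectomorphism $f$, put $e^f_m(x)=\frac1m\sum_{k=1}^m\delta_{f^k(x)}$. By Birkhoff's theorem $e^f_m(x)$ has a limit $e^f(x)$ for almost every $x$, and $\hat e=e^f_*\Leb$ is the ergodic decomposition. Following \cite{Ber22}, the upper and lower \emph{orders of local emergence} $\overline O\mathcal E_{loc}(f)$ and $\underline O\mathcal E_{loc}(f)$ are the upper and lower limits, as $\epsilon\to0$, of
\[\int\frac{\log|\log\hat e(B(\nu,\epsilon))|}{|\log\epsilon|}\,d\hat e(\nu).\]
Balls are open. Both orders are at most $2d$. Indeed, $\mathcal M(\M)$ can be partitioned into $N\le\exp(\epsilon^{-2d+o(1)})$ sets of diameter less than $\epsilon$ \cite[Theorem 1.3]{BB21}. Then $\int|\log\hat e(B(\nu,\epsilon))|\,d\hat e\le\log N$, and Jensen's inequality gives the bound. Our lower bounds will be uniform in the center of the ball, that is, they will concern
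\[\beta_f(\epsilon)=\sup_{\nu}\hat e(B(\nu,\epsilon)).\]

\section{AbC Principle}\label{sec:abc}

The following definition is a variant of the one in \cite{Ber24}.

\begin{defin}[AbC scheme]\label{def:scheme}
An \emph{AbC scheme} is a pair of rules governing the choice of $h_n\in\Symp_\star(\M)$ and $\alpha_n\in\Q^d$, starting from $h_0=\id$ and $\alpha_0=0$. Each rule may depend on all earlier choices. For $n\ge0$:
\begin{enumerate}[label=\alph*)]
\item The first rule provides an even integer $q_n\ge2$ with $q_n\alpha_n\in\Z^d$, a map $g_n\in\Ham_{q_n}$, and a neighbourhood $\mathcal U_n$ of $h_n\circ g_n$ in $\Symp_\star(\M)$. Then $h_{n+1}$ may be any element of $\mathcal U_n$ such that $h_n^{-1}\circ h_{n+1}$ commutes with $\T[q_n]$.
\item Given $h_{n+1}$, the second rule provides a set $A_n\subset\Q^d$ whose closure contains $\alpha_n$. Then $\alpha_{n+1}$ may be any element of $A_n$.
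\end{enumerate}
A map $f$ is \emph{constructed from the scheme} if it is the $C^\infty$ limit of $f_n=h_n\circ R_{\alpha_n}\circ h_n^{-1}$ for some such choices.
\end{defin}

In Sections \ref{sec:wm} and \ref{sec:em} we prove the next two propositions. We denote by $\mathrm{Fix}\subset Z$ the finite set of fixed points of the torus action.

\begin{prop}\label{prop:wm}
There is a scheme such that every map constructed from it is weakly mixing, has $\mathrm{Fix}$ as its set of periodic points, coincides with a rotation on $Z$, and has no ergodic measure other than $\Leb$ and measures supported by $Z$.
\end{prop}

\begin{prop}\label{prop:em}
There is a scheme such that every map $f$ constructed from it has $\mathrm{Fix}$ as its set of periodic points and satisfies
\begin{equation}\label{eq:beta}
\limsup_{\epsilon\to0}\frac{\log|\log\beta_f(\epsilon)|}{|\log\epsilon|}\ge2d,\qquad
\liminf_{\epsilon\to0}\frac{\log|\log\beta_f(\epsilon)|}{|\log\epsilon|}\ge d .
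\end{equation}
\end{prop}

Analyticity is supplied by the following theorem, proved in Section \ref{sec:proof}.

\begin{theorem}[AbC Principle]\label{thm:princ}
For every AbC scheme on $\M$, there are a map $f$ constructed from it and a smooth symplectomorphism $\psi$ of $\M$ such that $\psi\circ f\circ\psi^{-1}$ is analytic.
\end{theorem}

If $\M$ is closed, such an $f$ is $C^1$-close to a conjugate of a rotation, hence symplectically isotopic to the identity. Since $H^1(\M,\R)=0$, the map $f$ and its conjugates are then Hamiltonian.

\begin{proof}[Proof of Theorem \ref{thm:A}]
Apply the Principle to the scheme of Proposition \ref{prop:wm} and put $F=\psi\circ f\circ\psi^{-1}$. If $d=1$, the set $Z$ has two components. Each is a fixed point, or a circle on which $f$ is a rotation without periodic points. So each carries exactly one invariant probability measure.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
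Apply the Principle to the scheme of Proposition \ref{prop:em} and put $F=\psi\circ f\circ\psi^{-1}$. We have $\beta_F(\epsilon)\le\beta_f(\mathrm{Lip}(\psi^{-1})\epsilon)$, so $F$ satisfies \eqref{eq:beta}. The theorem follows, as the upper order is at most $2d$.
\end{proof}

Both schemes use the same second rule, which we now describe. Put
\[E_n(x)=(h_n)_*\mu_{y(h_n^{-1}(x))}.\]

\begin{lemma}\label{lem:angles}
Any first rule can be completed by a second rule so that every constructed map $f$ satisfies the following.
\begin{enumerate}[label=\roman*)]
\item The map $f$ coincides with a rotation on $Z$, and its set of periodic points is $\mathrm{Fix}$.
\item For each $n\ge1$ there is $m_n\ge n$ such that $d_K(e^f_{m_n}(x),E_n(x))<1/n$ for all $x\in\M$.
\item For each $n\ge 1$ and $t\in\T^d$ there is $k\ge1$ such that $d_{C^0}(f^k,h_n\circ R_t\circ h_n^{-1})<1/n$.
\end{enumerate}
\end{lemma}

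\begin{proof}
Suppose that $h_n$ is given, with $n\ge1$, and let $\eta>0$. Consider the vectors $\alpha$ such that every open $\eta$-ball of $\T^d$ contains a multiple of $\alpha$, and such that for $1\le k\le n$ the fixed points of $R_{k\alpha}$ are nondegenerate and form the set $\mathrm{Fix}$. These vectors form an open set containing all totally irrational vectors. So its rational points are dense.

Let $\alpha_n$ be such a rational point, and let $m_n\ge n$ be a multiple of its order. The finite group generated by $\alpha_n$ has a fundamental domain in the $\eta$-ball, so its uniform measure is $\eta$-close to the Haar measure. Hence, if $\eta$ is small in terms of $h_n$ and $n$, the map $f_n$ satisfies ii) and iii) at rank $n$, with $k\le m_n$ and with $1/(2n)$ in place of $1/n$. Only finitely many iterates are involved. So there is $r_n>0$ with the following property: a symplectomorphism which fixes $\mathrm{Fix}$ pointwise and is $r_n$-close to $f_n$ in the $C^1$ distance satisfies ii) and iii) at rank $n$, and has no other periodic point of period at most $n$.

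We have $h_n\circ R_{\alpha_{n-1}}\circ h_n^{-1}=f_{n-1}$, so $f_n\to f_{n-1}$ as $\alpha_n\to\alpha_{n-1}$. Let $A_{n-1}$ be the set of rational points $\alpha_n$ as above which also satisfy $|\alpha_n-\alpha_{n-1}|<2^{-n}$ and $d_{C^1}(f_n,f_{n-1})<2^{-n}r_j$ for $1\le j<n$. Then $d_{C^1}(f,f_j)<r_j$ for every $j\ge1$. Finally $f_n=R_{\alpha_n}$ on $Z$, and $(\alpha_n)$ converges.
\end{proof}

\section{Weak mixing}\label{sec:wm}

\subsection{Prescribing the images of the tori}

All our conjugacies come from the next lemma. It rests on a form of Katok's Basic Lemma, recalled in Appendix \ref{app}.

\begin{lemma}\label{lem:real}
Let $U\subset\inter P$ be open, convex and nonempty. Let $(\lambda_y)_{y\in U}$ be a measurable family of $\T[q]$-invariant probability measures on $\M_U$, whose average over $U$ is $\Leb_U$. For every $\epsilon>0$ there is $g\in\Ham_q(U)$ such that
\[\int_U d_K(g_*\mu_y,\lambda_y)\,dy<\epsilon .\]
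\end{lemma}

\begin{proof}
Partition $\M_U$ into measurable sets $C_1,\dots,C_l$, each of which is the $\T[q]$-orbit of a set of diameter at most $\epsilon/4$. By averaging test functions over $\T[q]$, we see that any two $\T[q]$-invariant probability measures on $\M_U$ satisfy
\[d_K(\nu,\nu')\le\epsilon/2+\sum_j|\nu(C_j)-\nu'(C_j)|.\]
With $\{\cdot\}$ denoting the fractional part, put
\[B_j=\Big\{(\theta,y)\in\M_U:\ \sum_{i<j}\lambda_y(C_i)\le\{q\theta_1\}<\sum_{i\le j}\lambda_y(C_i)\Big\}.\]
These sets form a $\T[q]$-invariant partition with $\mu_y(B_j)=\lambda_y(C_j)$, and so $\Leb(B_j)=\Leb(C_j)$. Lemma \ref{lem:katok} gives $g\in\Ham_q(U)$ with $\sum_j\Leb(g(B_j)\triangle C_j)<\epsilon/2$. The measure $g_*\mu_y$ is $\T[q]$-invariant, and
\[|g_*\mu_y(C_j)-\lambda_y(C_j)|\le\mu_y(B_j\triangle g^{-1}(C_j)).\]
It remains to integrate over $y$.
\end{proof}

\subsection{Two conjugacies}

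Let $\mathcal C$ be the compact convex set of measures $t\,\Leb+(1-t)\nu$, where $t\in[0,1]$ and $\nu$ is a probability measure supported by $Z$. It is preserved by $\Symp_\star(\M)$. The idea of bringing every orbit close to such a set comes from \cite{FK04}, and that of obtaining weak mixing by stretching from \cite{AK70,FS05}.

\begin{lemma}\label{lem:two}
Let $q\ge1$ and $\epsilon>0$.
\begin{enumerate}[label=\alph*)]
\item There is $g\in\Ham_q$ such that $d_K(g_*\mu_y,\mathcal C)<\epsilon$ for every $y\in P$.
\item There are $g\in\Ham_q$ and $t\in\T^d$ such that $d_K\big((g,g\circ R_t)_*\Leb,\Leb\otimes\Leb\big)<\epsilon$.
\end{enumerate}
\end{lemma}

\begin{proof}
It suffices to obtain bounds $O(\epsilon)$ with absolute constants, for $\epsilon<1/2$. Choose open sets $U\Subset W\Subset\inter P$, with $U$ convex, such that $|P\setminus U|<\epsilon$ and every point outside $\M_U$ is $\epsilon$-close to $Z$. Apply Lemma \ref{lem:real} with $\lambda_y=\Leb_U$. By Markov's inequality, for each $\gamma>0$ there is $g_\gamma\in\Ham_q(U)$ such that
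\begin{equation}\label{eq:most}
d_K((g_\gamma)_*\mu_y,\Leb)<2\epsilon\quad\text{for all $y\in U$ outside a set of measure less than $\gamma$.}
\end{equation}
Let $\chi:\inter P\to[0,1]$ be smooth, compactly supported, and equal to $1$ on $W$. Let $\eta>0$ be so small that $W$ contains the closed $2\eta\sqrt d$-neighbourhood of $U$. For a multiple $N$ of $q$, let $V_N\in\Ham_q$ be the time-one map of $-\frac{\eta}{2\pi N}\chi(y)\sum_k\sin(2\pi N\theta_k)$. It moves $y$ by at most $\eta\sqrt d$. With $c(\theta)=(\cos2\pi\theta_k)_k$, we have
\begin{equation}\label{eq:shear}
V_N(\theta,y)=(\theta,y+\eta c(N\theta))\quad\text{if }\dist(y,U)\le\eta\sqrt d .
\end{equation}
Note that $c(\theta)$ has an absolutely continuous law on $\R^d$ when $\theta$ is uniform.

\smallskip
a) Fix $\eta$. Choose $\gamma$ such that the law of $\eta c(\theta)$ gives mass less than $\epsilon$ to every set of measure less than $\gamma$. Put $g=g_\gamma\circ V_N$. If $\dist(y,U)>\eta\sqrt d$, then $g_*\mu_y$ is carried by the complement of $\M_U$, so it is $\epsilon$-close to $\mathcal C$. For the other values of $y$, formula \eqref{eq:shear} shows that, uniformly in $y$,
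\[g_*\mu_y\longrightarrow\int_{\T^d}(g_\gamma)_*\mu_{y+\eta c(\theta)}\,d\theta\qquad\text{as }N\to\infty .\]
The integrand is $2\epsilon$-close to $\mathcal C$ unless $y+\eta c(\theta)$ lies in the exceptional set of \eqref{eq:most}. This happens with probability less than $\epsilon$. So the limit is $3\epsilon$-close to $\mathcal C$, and it suffices to take $N$ large.

\smallskip
b) Take $\gamma=\epsilon$ and $t=(\frac1{2q},\dots,\frac1{2q})$, so that $c(q(\theta+t))=-c(q\theta)$. Let $T_N$ be the time-one map of $N\chi(y)|y|^2/2$. It is equal to $(\theta+Ny,y)$ on $\M_W$. Let $x=(\theta,y)$ have law $\Leb_U$, and put $y^\pm=y\pm\eta c(q\theta)$. Then
\[\big(T_NV_q(x),\,T_NV_qR_t(x)\big)=\big((\theta+Ny^+,y^+),\,(\theta+t+Ny^-,y^-)\big).\]
The law of $(y^+,y^-)$ is absolutely continuous on $\R^{2d}$. By the Riemann--Lebesgue lemma, for every continuous $\phi$ and every nonzero $(k,k')\in\Z^{2d}$,
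\[\mathbb E\Big[\phi(y^+,y^-)\,e^{2\pi i(k\cdot\theta+k'\cdot(\theta+t))}\,e^{2\pi iN(k\cdot y^++k'\cdot y^-)}\Big]\longrightarrow0\qquad\text{as }N\to\infty.\]
Hence the law of the above pair tends to $\mathbb E[\mu_{y^+}\otimes\mu_{y^-}]$. As $\eta\to0$, this measure tends to the average of $\mu_y\otimes\mu_y$ over $U$. By \eqref{eq:most}, the image of this average by $g_\gamma\times g_\gamma$ is $O(\epsilon)$-close to $\Leb\otimes\Leb$. Since $|P\setminus U|<\epsilon$, the map $g=g_\gamma\circ T_N\circ V_q$ works if we take $\eta$ small and then $N$ large.
\end{proof}

\subsection{Proof of the realization}

\begin{proof}[Proof of Proposition \ref{prop:wm}]
At step $n$, let $q_n$ be the least positive even integer with $q_n\alpha_n\in\Z^d$. The map $h_n$ is Lipschitz and preserves $\Leb$ and $\mathcal C$. So Lemma \ref{lem:two} provides $g_n\in\Ham_{q_n}$, and $t_n\in\T^d$ if $n$ is odd, such that $h=h_n\circ g_n$ satisfies
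\begin{align}
\max_{y\in P}d_K(h_*\mu_y,\mathcal C)&<\tfrac1{n+1}&&\text{if $n$ is even},\label{eq:even}\\
d_K\big((h,h\circ R_{t_n})_*\Leb,\Leb\otimes\Leb\big)&<\tfrac1{n+1}&&\text{if $n$ is odd}.\label{eq:odd}
\end{align}
These conditions on $h$ are open, and we let them define $\mathcal U_n$. We complete this first rule by Lemma \ref{lem:angles}. Let $f$ be constructed from the scheme. The claims on periodic points and on $f|_Z$ are item i) of that lemma.

Let $\nu$ be an ergodic measure of $f$, and let $n$ be odd. By ii) and \eqref{eq:even}, every $e^f_{m_n}(x)$ is $2/n$-close to $\mathcal C$. Hence so is $\nu=\int e^f_{m_n}(x)\,d\nu(x)$, and therefore $\nu\in\mathcal C$. Since $Z$ is invariant, either $\nu(Z)=1$, or $\nu(Z)=0$ and $\nu=\Leb$.

Next, we have $(h,h\circ R_t)_*\Leb=(\id,h\circ R_t\circ h^{-1})_*\Leb$. By iii) and \eqref{eq:odd}, there are integers $k_j$ such that $(\id,f^{k_j})_*\Leb\to\Leb\otimes\Leb$. By density of continuous functions, $\langle\phi\circ f^{k_j},\phi\rangle\to0$ for every $\phi\in L^2(\Leb)$ of zero mean. If $\phi$ is an eigenfunction, this scalar product has modulus $\|\phi\|_2^2$. So there is no nonzero eigenfunction of zero mean, and $f$ is weakly mixing.
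\end{proof}

\section{Local emergence at every scale}\label{sec:em}

We keep a region near $Z$ on which the conjugacies have almost no distortion. At each step we use one shell of this region to add an independent random term to the ergodic components. A term depending only on the actions commutes with all rotations. Its scale can thus be chosen independently of $q_n$, and this gives the lower order. A second term, depending on all the variables and living at a much smaller scale, gives the upper order.

\subsection{Lemma for emergence}

For a random signed measure $S$ with constant total mass, define the concentration function
\[Q(S,\epsilon)=\sup_\nu\mathbb P(\|S-\nu\|<\epsilon),\]
where $\nu$ ranges over the signed measures of that mass. Conditioning and Markov's inequality give respectively:
\begin{enumerate}[label=(Q\arabic*)]
\item if $S$ and $S'$ are independent, then $Q(S+S',\epsilon)\le\min\{Q(S,\epsilon),Q(S',\epsilon)\}$;
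\item if $S$ and $S'$ have the same mass and $\mathbb E\|S-S'\|<\tau^2$, then $Q(S,\epsilon)\le Q(S',\epsilon+\tau)+\tau$.
\end{enumerate}
The next lemma uses the Hamming distance to separate measures, in the spirit of \cite{BB21,Ber22}.

\begin{lemma}\label{lem:signs}
There is $c>0$, depending only on $\M$, with the following property. Let $q\ge1$, let $K,K'\subset\inter P$ be disjoint cubes of side $r$, and let $h\in\Symp_\star(\M)$ satisfy $\|(Dh)^{-1}\|\le2$ on $\M_K$. Then there is $c'\in(0,1)$ such that for all $m,m'\ge1$ there is a random function $\zeta:\M\to[-1,1]$ for which:
\begin{enumerate}[label=\roman*)]
\item $\zeta$ is $\T[q]$-invariant, is supported in $\M_{K\cup K'}$, has zero integral, and $\mathbb E\zeta=0$;
\item the random measure $\Xi=h_*(\zeta\,\Leb)$ satisfies
\[Q\big(\Xi,c\,r^{d+1}/m\big)\le e^{-m^d/8}\qquad\text{and}\qquad Q\big(\Xi,c'/m'\big)\le e^{-(m')^{2d}/8}.\]
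\end{enumerate}
\end{lemma}

\begin{proof}
We start with a general estimate. Let $b_1,\dots,b_N$ be smooth functions with disjoint supports and zero integrals, such that $\int b_i^2\,d\Leb=a$ and $|\nabla(b_i\circ h^{-1})|\le L$. For $\xi\in\{\pm1\}^N$ put $\Xi(\xi)=h_*(\sum\xi_ib_i\,\Leb)$. If $\xi$ and $\xi'$ differ in $k$ places, the $1$-Lipschitz function $\frac1{2L}\sum(\xi_i-\xi'_i)\,b_i\circ h^{-1}$ shows that $\|\Xi(\xi)-\Xi(\xi')\|\ge2ak/L$. If both measures lie in one ball of radius $aN/(4L)$, then $k<N/4$. For independent fair signs, Hoeffding's inequality therefore gives
\begin{equation}\label{eq:hoeff}
Q\big(\Xi(\xi),aN/(4L)\big)\le e^{-N/8}.
\end{equation}

Fix a nonzero smooth function $b:\R^d\to[-1,1]$ of zero integral, compactly supported in $(0,1)^d$. Cut $K$ into $N=m^d$ cubes with lower corners $y_i$, and put $b_i(y)=b(m(y-y_i)/r)$. Then $a=c_1(r/m)^d$. We may take $L=c_2m/r$, since the moment map is smooth and $\|(Dh)^{-1}\|\le2$ on the supports. Here $c_1$ and $c_2$ depend only on $\M$ and $b$. The radius in \eqref{eq:hoeff} is then $c\,r^{d+1}/m$, with $c=c_1/(4c_2)$.

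Likewise cut $K'$ into $(m')^d$ cubes with lower corners $y_i'$, and consider the functions
\[b\big(m'(y-y'_i)/r\big)\;b\big(m'\{q\theta\}-j\big),\qquad j\in\{0,\dots,m'-1\}^d,\]
where the fractional part is taken coordinatewise. They are smooth and $\T[q]$-invariant. Now $N=(m')^{2d}$, $a=c_3(m')^{-2d}$ and $L=c_4m'$, where $c_3$ and $c_4$ do not depend on $m'$. So the radius in \eqref{eq:hoeff} is at least $c'/m'$ for some $c'\in(0,1)$.

Let $\zeta$ be the sum of the functions of both families, with independent fair signs. Then i) is clear, and ii) follows from \eqref{eq:hoeff} and (Q1).
\end{proof}

\subsection{AbC scheme}

Translate the moment map so that $0\in\inter P$, and put $U_n=\frac{n+1}{n+2}\inter P$. There is $c_0>0$ such that $U_{n+1}\setminus U_n$ contains two disjoint cubes $K_n,K'_n$ of side $r_n=c_0(n+1)^{-2}$. The scheme will maintain the condition
\begin{equation}\label{eq:dist}
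\|(D_xh_n)^{-1}\|<2\qquad\text{for every }x\in\M\setminus\M_{U_n},
\end{equation}
which holds for $n=0$. Let $Y_n$ be uniformly distributed in $U_n$, and consider the random measure
\[S_n=|U_n|\,(h_n)_*\mu_{Y_n}.\]

At step $n$, let $q_n$ be the least positive even integer with $q_n\alpha_n\in\Z^d$. Lemma \ref{lem:signs} applies to $q_n$, $K_n$, $K'_n$, $h_n$ and gives a constant $c'_n$. Take $m=2^n$ and an integer $m'_n\ge\max\{2^n,(c'_n)^{-n}\}$. We obtain $\zeta_n$ and $\Xi_n$, which we take independent of $Y_n$, such that
\begin{equation}\label{eq:scales}
\begin{aligned}
Q(\Xi_n,\epsilon_n)&\le p_n, &\quad\text{where }\ \epsilon_n&=c\,r_n^{d+1}2^{-n},& p_n&=e^{-2^{nd}/8},\\
Q(\Xi_n,\epsilon'_n)&\le p'_n, &\quad\text{where }\ \epsilon'_n&=c'_n/m'_n,& p'_n&=e^{-(m'_n)^{2d}/8}.
\end{aligned}
\end{equation}
Put $\tau_n=2^{-n-2}\min_{k\le n}\min\{\epsilon_k,\epsilon'_k,p_k,p'_k\}$, and
\[\lambda=\frac1{|U_{n+1}|}\Big(|U_n|\,\mu_{Y_n}+\big(\mathbf 1_{\M_{U_{n+1}\setminus U_n}}+\zeta_n\big)\Leb\Big).\]
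This is a random $\T[q_n]$-invariant probability measure on $\M_{U_{n+1}}$, with expectation $\Leb_{U_{n+1}}$. Since $U_{n+1}$ is a nonatomic standard probability space, $\lambda$ has the law of $\lambda_{Y_{n+1}}$ for some measurable family $(\lambda_y)_{y\in U_{n+1}}$. By Lemma \ref{lem:real} there is $g_n\in\Ham_{q_n}(U_{n+1})$ such that $h=h_n\circ g_n$ satisfies
\begin{equation}\label{eq:couple}
\mathbb E\,d_K\big(h_*\mu_{Y_{n+1}},(h_n)_*\lambda_{Y_{n+1}}\big)<\tau_n^2 .
\end{equation}
The map $h$ also satisfies \eqref{eq:dist} at rank $n+1$, because $g_n$ is compactly supported in $\M_{U_{n+1}}$. These two conditions on $h$ are open, and we let them define $\mathcal U_n$. We complete this first rule by Lemma \ref{lem:angles}.

\subsection{Proof of the realization}

\begin{proof}[Proof of Proposition \ref{prop:em}]
Let $f$ be constructed from the scheme. By Lemma \ref{lem:angles}, its set of periodic points is $\mathrm{Fix}$. The random measure $|U_{n+1}|(h_n)_*\lambda$ is the sum of $S_n$, $\Xi_n$ and a deterministic measure. So \eqref{eq:couple}, (Q1) and (Q2) give, for every $\epsilon>0$,
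\[Q(S_{n+1},\epsilon)\le\min\{Q(S_n,\epsilon+\tau_n),\,Q(\Xi_n,\epsilon+\tau_n)\}+\tau_n .\]
We have $\sum_{n\ge k}\tau_n\le\frac12\min\{\epsilon_k,\epsilon'_k,p_k,p'_k\}$. Iterating the last inequality down to rank $k$ and using \eqref{eq:scales}, we get for all $n>k$
\[Q(S_n,\epsilon_k/2)\le2p_k\qquad\text{and}\qquad Q(S_n,\epsilon'_k/2)\le2p'_k .\]

By item ii) of Lemma \ref{lem:angles} and Birkhoff's theorem, $E_n(x)\to e^f(x)$ for almost every $x$. The law of $E_n$ under $\Leb$ is that of $(h_n)_*\mu_Y$, with $Y$ uniform in $P$. Since $|U_n|\to1$, the law of the random probability measure $S_n+(1-|U_n|)\Leb$ converges to $\hat e$. The portmanteau theorem, applied to open balls, yields
\[\beta_f(\epsilon_k/2)\le2p_k\qquad\text{and}\qquad\beta_f(\epsilon'_k/2)\le2p'_k\qquad\text{for every }k.\]

For $k\ge1$ we have $\log m'_k\le|\log\epsilon'_k|\le(1+1/k)\log m'_k$. So the second bound gives the first half of \eqref{eq:beta}. Finally, the sequence $\epsilon_k$ decreases to $0$. If $\epsilon_{k+1}/2<\epsilon\le\epsilon_k/2$ with $k$ large, then $|\log\epsilon|=k\log2+O(\log k)$, while
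\[\log|\log\beta_f(\epsilon)|\ge\log|\log(2p_k)|=kd\log2-O(1).\]
This gives the second half of \eqref{eq:beta}.
\end{proof}

\section{Proof of the Principle}\label{sec:proof}

If $\M$ is closed, put $\hM=\M$ and $\hat P=P$. Otherwise we view $\M$, analytically and symplectically, as the part over $P$ of a closed toric manifold $\hM$ with polytope $\hat P=2P$. This manifold is $\C P^d$ for the ball and the sphere for the cylinder.

Let $s$ be the real polynomial on $\R^d$ equal to the product of the affine functions which define the facets of $\hat P$ and of $P$. We also write $s$ for $s\circ y$. Thus $Z=\M\cap\{s=0\}$. The elements of $\Ham_q$ extend to $\hM$ by the identity. Conversely, a symplectomorphism of $\hM$ equal to the identity near $\{s=0\}$ preserves each component of $\{s\ne0\}$, so it restricts to an element of $\Symp_\star(\M)$.

Put $\A=\T^d\times\R^d$ and $\A_\C=\C^d/\Z^d\times\C^d$, with the form $\Omega_0=\sum dy_k\wedge d\theta_k$ and the standard complex structure $J_{\mathrm{st}}$. We identify $\hM\setminus\{s=0\}$ with the open set $\{y\in\hat P,\ s(y)\ne0\}$ of $\A$. A map of $\A_\C$ is called \emph{real} if it commutes with complex conjugation.

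\subsection{Complex action-angle coordinates}

Write $\hat P=\bigcap_j\{\ell_j\ge0\}$, with $\ell_j(y)=v_j\cdot y+c_j$ and $v_j\in\Z^d$ primitive. In Delzant's model \cite{Dz88}, $\hM$ is the quotient of the set
\[\{(z_j)_j:\ \pi|z_j|^2=\ell_j(y)\text{ for all $j$, for some }y\in\hat P\}\]
by the free action of a torus, and the angles are $\theta=\frac1{2\pi}\sum_j(\arg z_j)v_j$. Hence $e^{4\pi i\theta_k}=\prod_j(z_j/\bar z_j)^{v_{jk}}$. Now $z_j/\bar z_j=\pi z_j^2/\ell_j$ and $\bar z_j/z_j=\pi\bar z_j^2/\ell_j$. So for $N$ large, the functions
\[u_k^\pm=s^Ne^{\pm4\pi i\theta_k}\]
are given by polynomials in $z$ and $\bar z$. They therefore extend analytically to $\hM$.

Let $(D^+,J)$ be a complexification of $\hM$, with an antiholomorphic involution $\sigma$ whose fixed set is $\hM$. After shrinking, $D^+$ is connected, and $y$, $u^\pm_k$, $\Omega$ and the generators of the action extend holomorphically, with $\Omega$ nondegenerate. For $\xi\in\R^d$, let $X^\xi$ be the extended generator of $t\mapsto R_{t\xi}$, seen as a real vector field. It is tangent to the level sets of $s$.

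Since $u_k^+u_k^-=s^{2N}$, the formula $e^{4\pi i\theta_k}=u_k^+/s^N$ defines $\theta_k$ modulo $\frac12\Z$ wherever $s\neq0$. We obtain a holomorphic map
\[\Phi=(\theta,y):D^+\setminus\{s=0\}\longrightarrow\A_\C/\T[2].\]
The identity theorem on the connected set $D^+\setminus\{s=0\}$ gives
\[\Phi^*\Omega_0=\Omega,\qquad\Phi\circ\sigma=\overline\Phi,\qquad\Phi_*X^\xi=\xi\cdot\partial_\theta .\]
In particular $\Phi$ is a local biholomorphism. We fix a $\sigma$-invariant open neighbourhood $D\Subset D^+$ of $\hM$, and put $D^*=D\setminus\{s=0\}$.

\subsection{Entire approximation}

Call an entire function on $\A_\C$ \emph{$q$-complete} if it is real on $\A$, is $\T[q]$-invariant, and has a Hamiltonian flow defined on $\A_\C$ for all real times. Let $\mathcal G_q$ be the group generated by these flows. Its elements are real biholomorphisms of $\A_\C$ which preserve $\Omega_0$, commute with $\T[q]$, and are exact symplectic on $\A$. The next lemma extends \cite[Theorem 1.8]{Ber22}. As in \cite{Ber22}, it uses twist maps, and its second step is the argument of Anders\'en and Lempert \cite{AL92}.

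\begin{lemma}\label{lem:entire}
Let $\delta>0$, and let $g$ be the time-one map of a smooth $\T[q]$-invariant Hamiltonian $H_t$ on $\A$, supported in $\{y\in\hat P,\ |s(y)|\ge8\delta\}$. There is a sequence $G_j\in\mathcal G_q$ which converges to $g$ in the $C^\infty$ topology on compact subsets of $\A$, and to the identity uniformly on compact subsets of $\{|s(y)|<7\delta\}\subset\A_\C$.
\end{lemma}

\begin{proof}
By a diagonal argument, it suffices to approximate $g$ in $C^r$ on $\T^d\times B$ and the identity on $L$. Here $r\geq 1$, the closed ball $B\supset\hat P$ and the compact set $L\subset\{|s|<7\delta\}$ are fixed. Take a larger closed ball $B'$ and a compact neighbourhood $L'\subset\{|s|<7\delta\}$ of $L$. Let $\mathcal P$ be the real span of the functions $p(y)\cos(2\pi k\cdot\theta)$ and $p(y)\sin(2\pi k\cdot\theta)$, where $p$ is a real polynomial and $k\in q\Z^d$.

\smallskip
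\emph{Step 1: a polynomial Hamiltonian.} Let $\kappa:\R\to[0,1]$ be smooth, equal to $0$ on $[-7\delta,7\delta]$ and to $1$ outside $(-8\delta,8\delta)$. Then $\kappa(s)H_t=H_t$. Choose $\tilde H_t\in\mathcal P$, polynomial in $t$, which is $C^{r+1}$-close to $H_t$ on $[0,1]\times\T^d\times B'$.

Let $I$ be a compact interval containing $0$ and $s(B')$, and let $\Delta$ be the closed complex disk of radius $7\delta$. The compact set $I\cup\Delta$ has connected complement. The function equal to $\kappa^{(r+1)}$ on $I$ and to $0$ on $\Delta$ is continuous on this set and holomorphic in its interior. By Mergelyan's theorem it is a uniform limit of polynomials, which we may take real by symmetry. Integrating $r+1$ times from $0$, we get a real polynomial $\varphi$ which is as close as we wish to $\kappa$ in $C^{r+1}(I)$ and to $0$ on $\Delta$.

Put $K_t=\varphi(s(y))\tilde H_t\in\mathcal P$. On $\A$ we have
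\[K_t-H_t=(\varphi-\kappa)(s)\,\tilde H_t+\kappa(s)(\tilde H_t-H_t).\]
Choosing first $\tilde H_t$ and then $\varphi$, we make $K_t-H_t$ arbitrarily $C^{r+1}$-small on $\T^d\times B'$, and $K_t$ arbitrarily small on $L'$. The flow of $K_t$ then exists up to time $1$ on $L\cup(\T^d\times B)$. Its time-one map is $C^r$-close to $g$ on $\T^d\times B$ and, by Cauchy's estimates, close to the identity on $L$.

\smallskip
\emph{Step 2: splitting into complete flows.} A real polynomial $p(y)$ is $q$-complete, with flow $(\theta+t\nabla p(y),y)$. Let $k\in q\Z^d\setminus\{0\}$, and let $c(\theta)$ be $\cos(2\pi k\cdot\theta)$ or $\sin(2\pi k\cdot\theta)$. For real $a$, the map $(\theta,y)\mapsto(\theta,y+a\,c(\theta)k)$ is a real symplectic biholomorphism commuting with $\T[q]$. So $p(y+a\,c(\theta)k)$ is $q$-complete. This function is polynomial in $a$. Its derivative at $a=0$, which is $c(\theta)\,k\cdot\nabla p(y)$, is thus a linear combination of finitely many of its values. As $p\mapsto k\cdot\nabla p$ is onto on polynomials, every element of $\mathcal P$ is a linear combination of $q$-complete functions.

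We can therefore write $K_t=\sum_{i=1}^la_i(t)K^i$, with $a_i$ real polynomials and $K^i$ $q$-complete. If $\phi_i^t$ is the flow of $K^i$, the map $\phi_1^{\tau a_1(t)}\circ\dots\circ\phi_l^{\tau a_l(t)}\in\mathcal G_q$ equals $\id+\tau X_{K_t}+O(\tau^2)$ on compact sets. Compose these maps for $t=0,\tau,\dots,1-\tau$. By the Lie--Trotter formula (see \cite[\S4.8]{For17}), the result converges to the time-one map of $K_t$ as $\tau\to0$, uniformly on a complex neighbourhood of $L\cup(\T^d\times B)$. Cauchy's estimates give the $C^r$ convergence.
\end{proof}

We now cut $G_j$ off near $\{s=0\}$, keeping it symplectic on the real points. For $\rho>\max_{\hat P}|y|$, put
\[O=\{(\theta,y)\in\A_\C:\ |\mathrm{Im}\,\theta|<\rho,\ |y|<\rho,\ |s(y)|<6\delta\}.\]

\begin{lemma}\label{lem:cut}
In the setting of Lemma \ref{lem:entire}, for $j$ large there are a smooth symplectomorphism $\tilde g_j$ of $\A$ and a smooth real map $\Gamma_j:O\to\A_\C$, both commuting with $\T[q]$, such that:
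\begin{enumerate}[label=\roman*)]
\item $\tilde g_j\to g$ in $C^\infty$; moreover $\tilde g_j=\id$ where $y\notin\hat P$ or $|s|\le3\delta$, and $\tilde g_j=G_j$ where $y\in\hat P$ and $|s|\ge4\delta$;
\item $\Gamma_j\to\id$ uniformly on $O$ with all derivatives; moreover $\Gamma_j=\id$ where $|s|\le2\delta$, $\Gamma_j=G_j$ where $|s|\ge5\delta$, and $\Gamma_j=\tilde g_j$ on $O\cap(\T^d\times\hat P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $g^{-1}\circ G_j:(\theta,y)\mapsto(\Theta,Y)$ are exact symplectic, and tend to the identity in $C^\infty$ on compact subsets of $\A$. Let $B$ be an open ball containing $\hat P$. For $j$ large, these maps have generating functions $W_j$ on $\T^d\times B$:
\[y=Y+\partial_\theta W_j(\theta,Y),\qquad\Theta=\theta+\partial_YW_j(\theta,Y).\]
Normalized to have zero mean, $W_j$ is $\T[q]$-invariant and tends to $0$ in $C^\infty$. The closed sets
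\[\Lambda_0=\{Y\notin\inter\hat P\}\cup\{|s(Y)|\le3\delta\}\qquad\text{and}\qquad\Lambda_1=\{Y\in\hat P,\ |s(Y)|\ge4\delta\}\]
are disjoint, since $s$ vanishes on $\partial\hat P$. Take a smooth function $\chi_0(Y)$ equal to $0$ near $\Lambda_0$ and to $1$ near $\Lambda_1$. For $j$ large, $\chi_0W_j$ generates a symplectomorphism $k_j$ of $\A$. It tends to the identity, equals the identity over $\Lambda_0$, and equals $g^{-1}\circ G_j$ over $\Lambda_1$. So $\tilde g_j=g\circ k_j$ satisfies i).

On $O$, write $G_j=\id+u_j$, where $u_j:O\to\C^{2d}$ tends to $0$ with all derivatives by Cauchy's estimates. Let $\chi$ be smooth, equal to $0$ on $[0,3\delta]$ and to $1$ on $[4\delta,\infty)$. On $O\cap(\T^d\times\hat P)$ put
\[v_j=\tilde g_j-\id-\chi(|s|)\,u_j .\]
This real vector-valued function vanishes unless $3\delta\le|s|\le4\delta$. So it extends by zero to a smooth function on $\A$. It tends to $0$ in $C^\infty$, because $g=\id$ where $|s|<8\delta$.

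Choose an even bump function $\varrho$ on $\R^d$ with $\varrho(0)=1$. Take its support so small that $2\delta<|s(y+ib)|<5\delta$ whenever $y\in\hat P$, $3\delta\le|s(y)|\le4\delta$ and $\varrho(b)\ne0$. For $w=(\theta,y)\in O$, define
\[\Gamma_j(w)=w+\chi(|s(y)|)\,u_j(w)+\varrho(\mathrm{Im}\,y)\,v_j(\mathrm{Re}\,w).\]
This map is real, commutes with $\T[q]$, and satisfies ii).
\end{proof}

\subsection{Deformation of the complex structure}

\begin{prop}\label{prop:deform}
For every AbC scheme on $\M$, there are a real-analytic structure $\mathcal A$ on $\hM$, compatible with its smooth structure, and a symplectomorphism $f$ of $\hM$ preserving $\M$, such that:
\begin{enumerate}[label=\roman*)]
\item $f|_\M$ is constructed from the scheme;
\item $f$ and $\Omega$ are $\mathcal A$-analytic;
\item $\partial\M$ is an $\mathcal A$-analytic submanifold, on which $\mathcal A$ induces the standard analytic structure.
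\end{enumerate}
\end{prop}

\begin{proof}
Fix open neighbourhoods of $\hM$ such that $D_\infty\Subset D_{n+1}\Subset D_n\Subset D$ for all $n\ge0$. We construct numbers $\delta_n>0$, vectors $\alpha_n$, symplectomorphisms $h_n$ of $\hM$, and smooth maps
\[\Phi_n:D^*\to\A_\C/\T[2],\qquad f_n:D_n\to D_0 .\]
The sequence $(h_n|_\M,\alpha_n)$ will obey the scheme, and the following will hold.
\begin{enumerate}[label=\Roman*)]
\item $\Phi_n$ is a local diffeomorphism, $\Phi_n\circ\sigma=\overline{\Phi_n}$, and $\Phi_n=\Phi\circ h_n^{-1}$ on $\hM\cap D^*$. Where $|s|<\delta_n$, we have $\Phi_n=\Phi$ and $h_n=\id$.
\item If $x\in D_n$ and $\min\{|s(x)|,|s(f_n(x))|\}<\delta_n$, then $s(f_n(x))=s(x)$.
\item $\Phi_n\circ f_n=R_{\alpha_n}\circ\Phi_n$ on $D_n\cap D^*$, and $f_n=h_n\circ R_{\alpha_n}\circ h_n^{-1}$ on $\hM$.
\end{enumerate}
By I), the tensors $J_n=\Phi_n^*J_{\mathrm{st}}$ and $\Omega^{(n)}=\Phi_n^*\Omega_0$ extend to $D$, by $J$ and $\Omega$ near $\{s=0\}$. The structure $J_n$ is integrable and $\sigma$ is antiholomorphic for it. The form $\Omega^{(n)}$ is closed, has type $(2,0)$ for $J_n$, and restricts to $\Omega$ on $\hM$. By III) and the density of $D^*$, the map $f_n$ is $J_n$-holomorphic. We start with $\delta_0=1$, $\Phi_0=\Phi$, $\alpha_0=0$, $h_0=\id$ and $f_0=\id$.

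\smallskip
\emph{Choice of $h_{n+1}$ and $\Phi_{n+1}$.} The first rule gives $q_n$, $g_n$ and $\mathcal U_n$. Choose $\delta=\delta_{n+1}<\delta_n/6$ so small that Lemma \ref{lem:entire} applies to $g=g_n^{-1}$, with $q=q_n$. Choose $\rho$ so large that $O/\T[2]$ contains the relatively compact set $\Phi(D\cap\{\delta<|s|<6\delta\})$. Since $q_n$ is even, the maps $G_j$ and $\Gamma_j$ descend to the quotient by $\T[2]$. The map $\tilde g_j$ defines a symplectomorphism of $\hM$. For $j$ large, put $h_{n+1}=h_n\circ\tilde g_j^{-1}$ and
\begin{equation}\label{eq:glue}
\Phi_{n+1}=\begin{cases}
\Phi&\text{on }\{0<|s|<2\delta\},\\
\Gamma_j\circ\Phi&\text{on }\{\delta<|s|<6\delta\},\\
G_j\circ\Phi_n&\text{on }\{|s|>5\delta\}.
\end{cases}
\end{equation}
The formulas agree on the overlaps, by Lemma \ref{lem:cut} and because $\Phi_n=\Phi$ where $|s|<6\delta$.

For $j$ large, $h_{n+1}|_\M$ belongs to $\mathcal U_n$ and $\Phi_{n+1}$ is a local diffeomorphism. On $\hM$, the map $h_n$ is the identity where $|s|<6\delta$, so it preserves the set $\{|s|>5\delta\}$. Hence, by Lemma \ref{lem:cut}, each of the three formulas restricts to $\Phi\circ\tilde g_j\circ h_n^{-1}=\Phi\circ h_{n+1}^{-1}$ on $\hM$. This proves I) at rank $n+1$.

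The map $G_j$ preserves $J_{\mathrm{st}}$ and $\Omega_0$. So $(J_{n+1},\Omega^{(n+1)})$ differs from $(J_n,\Omega^{(n)})$ only in the region $\{\delta<|s|<6\delta\}$. There these pairs are the pull-backs of $(J_{\mathrm{st}},\Omega_0)$ by $\Gamma_j\circ\Phi$ and by $\Phi$. As $\Gamma_j\to\id$, we can fix $j$ such that
\begin{equation}\label{eq:cauchy}
\|J_{n+1}-J_n\|_{C^n(D)}+\|\Omega^{(n+1)}-\Omega^{(n)}\|_{C^n(D)}<2^{-n}.
\end{equation}
By II), the points $x$ and $f_n(x)$ belong to the same regions in \eqref{eq:glue}. Moreover $G_j$ and $\Gamma_j$ commute with $R_{\alpha_n}$. So III) gives
\begin{equation}\label{eq:equiv}
\Phi_{n+1}\circ f_n=R_{\alpha_n}\circ\Phi_{n+1}\qquad\text{on }D_n\cap D^*.
\end{equation}

\emph{Choice of $\alpha_{n+1}$ and $f_{n+1}$.} For $\xi\in\R^d$, pull back the constant field $\xi\cdot\partial_\theta$ by the local diffeomorphism $\Phi_{n+1}$. The result equals $X^\xi$ where $0<|s|<\delta$. It thus extends to a smooth vector field on $D$, which is linear in $\xi$. For $\xi$ small, its time-one map $\phi^\xi:D_{n+1}\to D_n$ is well defined, and it tends to the inclusion in $C^\infty$ as $\xi\to0$.

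Where $|s|<\delta$, the field is tangent to the level sets of $s$. So $s$ is constant along every trajectory which meets this region. Furthermore $\Phi_{n+1}\circ\phi^\xi=R_\xi\circ\Phi_{n+1}$ on $D_{n+1}\cap D^*$, and $\phi^\xi=h_{n+1}\circ R_\xi\circ h_{n+1}^{-1}$ on $\hM$.

Choose $\alpha_{n+1}\in A_n$ so close to $\alpha_n$ that
\[f_{n+1}=f_n\circ\phi^{\alpha_{n+1}-\alpha_n}\]
is defined on $D_{n+1}$ and is $2^{-n}$-close to $f_n$ in $C^n$ on the closure of $D_\infty$. Property II) passes to this composition. Property III) follows from \eqref{eq:equiv} and from the fact that $\tilde g_j$ commutes with $R_{\alpha_n}$. This completes the induction.

\smallskip
\emph{The limit.} By \eqref{eq:cauchy}, $J_n$ and $\Omega^{(n)}$ converge in $C^\infty$ to tensors $J_\infty$ and $\Omega^{(\infty)}$. The Nijenhuis tensor of $J_\infty$ vanishes, so $(D,J_\infty)$ is a complex manifold by the Newlander--Nirenberg theorem \cite{NN57}. The involution $\sigma$ is antiholomorphic for $J_\infty$. Its fixed set $\hM$ is therefore a real-analytic submanifold, and this defines $\mathcal A$.

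The maps $f_n$ converge in $C^\infty$ to a $J_\infty$-holomorphic map $D_\infty\to D$. Its restriction $f$ to $\hM$ is $\mathcal A$-analytic. It is a symplectomorphism, being a $C^\infty$ limit of symplectomorphisms of a closed manifold, and it satisfies i). The form $\Omega^{(\infty)}$ is closed and of type $(2,0)$, hence holomorphic, and it restricts to $\Omega$. This proves ii).

Finally, each component of $\partial\M$ is a regular level set $\{\ell(y)=0\}$, where $\ell$ is an affine factor of $s$. Near this component, the same equation defines a smooth $\sigma$-invariant $J$-complex hypersurface of $D$. At its points $s=0$, so $J_\infty=J$. It is thus also a $J_\infty$-complex hypersurface, with the same induced complex structure. Taking real points gives iii).
\end{proof}

\subsection{Return to the standard structure}

When $\partial\M$ is empty, the next lemma is the uniqueness theorem of Kutzschebauch and Loose \cite{KL00}. We include a proof in order to handle the boundary. It uses three classical facts about a closed real-analytic manifold \cite{Car57,Gra58}.
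\begin{itemize}
\item It embeds analytically in a Euclidean space. Hence it has an analytic metric and an analytic tubular retraction, and analytic functions are $C^1$-dense.
\item An analytic function on a closed analytic submanifold extends analytically.
\item Finitely many global analytic functions generate the ideal of such a submanifold at every point.
\end{itemize}

\begin{lemma}\label{lem:straight}
Let $\mathcal A$ be as in Proposition \ref{prop:deform}. There is a symplectomorphism $\psi$ of $\hM$ which preserves $\M$ and is an analytic diffeomorphism from $\mathcal A$ to the standard structure.
\end{lemma}

\begin{proof}
Put $\Sigma=\partial\M$, and let $e$ be an analytic embedding of the standard $\hM$ in a Euclidean space. The map $e|_\Sigma$ is $\mathcal A$-analytic, so it has an $\mathcal A$-analytic extension $e'$. Let $w_1,\dots,w_l$ be $\mathcal A$-analytic generators of the ideal of $\Sigma$. A partition of unity gives $e-e'=\sum w_ik_i$ with $k_i$ smooth. Replace the $k_i$ by $C^1$-close $\mathcal A$-analytic maps, and retract $e'+\sum w_ik_i$ onto $e(\hM)$. We get an analytic diffeomorphism $\psi_1$ from $\mathcal A$ to the standard structure. It is $C^1$-close to the identity and fixes $\Sigma$ pointwise, so it preserves each side of $\Sigma$.

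The form $\Omega'=(\psi_1)_*\Omega$ is analytic for the standard structure. It is $C^0$-close and cohomologous to $\Omega$, and has the same pull-back to $\Sigma$. By Hodge theory for an analytic metric and analytic elliptic regularity, $\Omega'-\Omega=d\vartheta$ with $\vartheta$ analytic.

The pull-back of $\vartheta$ to $\Sigma$ is closed, and we claim that it is exact. If $d\ge2$, then $\Sigma$ is empty or is a simply connected sphere. If $d=1$, each component of $\Sigma$ bounds a disk preserved by $\psi_1$, on which $\Omega'-\Omega$ has zero integral. This proves the claim. After subtracting the differential of an analytic extension of a primitive, we may assume that $\vartheta$ pulls back to $0$ on $\Sigma$.

The forms $\Omega_t=\Omega+t\,d\vartheta$, $t\in[0,1]$, are symplectic. Moser's vector field $V_t$, defined by $\iota_{V_t}\Omega_t=-\vartheta$, is analytic. Along $\Sigma$ it is $\Omega_t$-orthogonal to $T\Sigma$, and in particular to the characteristic line, so it is tangent to $\Sigma$. Its time-one map $\psi_2$ is analytic, preserves $\M$, and satisfies $\psi_2^*\Omega'=\Omega$. We take $\psi=\psi_2^{-1}\circ\psi_1$.
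\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:princ}]
Take $f$ from Proposition \ref{prop:deform} and $\psi$ from Lemma \ref{lem:straight}. Then $\psi\circ f\circ\psi^{-1}$ is an analytic symplectomorphism of the standard $\hM$. Both $f$ and $\psi$ preserve $\M$, and their restrictions to $\M$ are the required maps.
\end{proof}

\appendix

\section{Rearrangement by Hamiltonian maps}\label{app}

The following is a version of Katok's Basic Lemma \cite{Kat73}. We give the short proof available in our setting.

\begin{lemma}\label{lem:katok}
Let $U\subset\inter P$ be open, convex and nonempty. Let $(B_j)$ and $(C_j)$ be finite measurable partitions of $\M_U$ into $\T[q]$-invariant sets, with $\Leb(B_j)=\Leb(C_j)$ for all $j$. For every $\epsilon>0$ there is $g\in\Ham_q(U)$ such that $\sum_j\Leb(g(B_j)\triangle C_j)<\epsilon$.
\end{lemma}

\begin{proof}
Hamiltonians lift, so we may work on $X=(\T^d/\T[q])\times U$. The measure-preserving automorphisms of $X$ form a topological group for convergence in measure. In it, the closure $\mathcal H$ of the compactly supported Hamiltonian maps is a subgroup. Consider the grid of cubes of side $1/(qN)$, with $N\ge3$.

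We claim that any two cubes of $X$ sharing a face are exchanged by an element of $\mathcal H$ which is the identity elsewhere. Their union is $\Pi\times\Pi'$, where $\Pi$ is a rectangle in some plane $(\theta_k,y_k)$ and $\Pi'$ is a cube in the other variables. Place the origin at the center of $\Pi$. Take a norm $|\cdot|_*$ on the plane, smooth away from $0$, whose unit ball lies inside $\Pi$ and almost fills it.

The flow of $|z|_*^2$ commutes with dilations and with $-\id$. So its orbits have a common period $2\tau$, and its time-$\tau$ map is $-\id$. Multiply $\tau|z|_*^2$ by a cut-off function of $|z|_*$ supported in $(0,1)$, and by a cut-off function supported inside $\Pi'$. Take each of them equal to $1$ on an open set of almost full measure. The time-one map is then supported in $\Pi\times\Pi'$, and equals $(-\id)\times\id$ on most of it. Passing to the limit proves the claim.

Adjacent transpositions generate the permutations of any finite family of cubes which is connected through faces. So every such permutation is induced by an element of $\mathcal H$.

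Take a convex open set $U'\Subset U$ of almost full measure. For $N$ large, the cubes which meet $(\T^d/\T[q])\times U'$ lie in $X$ and are connected through faces. Up to an arbitrarily small measure, $(B_j)$ and $(C_j)$ coincide with two partitions of this family whose $j$-th parts contain the same number of cubes. Some element of $\mathcal H$ maps the first partition to the second. We approximate it by a Hamiltonian map.
\end{proof}

\begin{thebibliography}{AFLXZ20}
\addcontentsline{toc}{section}{Bibliography}

\bibitem[AFLXZ20]{AFLXZ} A. Avila, B. Fayad, P. Le Calvez, D. Xu and Z. Zhang. On mixing diffeomorphisms of the disc. \emph{Invent. Math.} 220, 2020.

\bibitem[AK70]{AK70} D. Anosov and A. Katok. New examples in smooth ergodic theory. Ergodic diffeomorphisms. \emph{Trans. Moscow Math. Soc.} 23, 1970.

\bibitem[AL92]{AL92} E. Anders\'en and L. Lempert. On the group of holomorphic automorphisms of $\C^n$. \emph{Invent. Math.} 110, 1992.

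\bibitem[BB21]{BB21} P. Berger and J. Bochi. On emergence and complexity of ergodic decompositions. \emph{Adv. Math.} 390, 2021.

\bibitem[Ber22]{Ber22} P. Berger. Analytic pseudo-rotations. arXiv:2210.03438.

\bibitem[Ber24]{Ber24} P. Berger. Analytic pseudo-rotations II: a principle for spheres, disks and annuli. arXiv preprint, 2024.

\bibitem[Ber26]{Ber26} P. Berger. Emergence in dynamical systems. arXiv:2609.28264.

\bibitem[BK19]{BK19} S. Banerjee and P. Kunde. Real-analytic AbC constructions on the torus. \emph{Ergodic Theory Dynam. Systems} 39, 2019.

\bibitem[Car57]{Car57} H. Cartan. Vari\'et\'es analytiques r\'eelles et vari\'et\'es analytiques complexes. \emph{Bull. Soc. Math. France} 85, 1957.

\bibitem[Del25]{Del25} Y. Delaporte. Analytic pseudo-rotations displaying ergodicity or emergence on the sphere and disk. arXiv:2507.13029.

\bibitem[Del26]{Del26} Y. Delaporte. Analytic symplectomorphisms displaying minimal ergodicity on the sphere, cylinder and disk. arXiv:2603.06053.

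\bibitem[Dz88]{Dz88} T. Delzant. Hamiltoniens p\'eriodiques et images convexes de l'application moment. \emph{Bull. Soc. Math. France} 116, 1988.

\bibitem[FK04]{FK04} B. Fayad and A. Katok. Constructions in elliptic dynamics. \emph{Ergodic Theory Dynam. Systems} 24, 2004.

\bibitem[FK14]{FK14} B. Fayad and A. Katok. Analytic uniquely ergodic volume preserving maps on odd spheres. \emph{Comment. Math. Helv.} 89, 2014.

\bibitem[For17]{For17} F. Forstneri\v c. \emph{Stein Manifolds and Holomorphic Mappings}. Second edition, Springer, 2017.

\bibitem[FS05]{FS05} B. Fayad and M. Saprykina. Weak mixing disc and annulus diffeomorphisms with arbitrary Liouville rotation number on the boundary. \emph{Ann. Sci. \'Ecole Norm. Sup.} 38, 2005.

\bibitem[Gra58]{Gra58} H. Grauert. On Levi's problem and the imbedding of real-analytic manifolds. \emph{Ann. of Math.} 68, 1958.

\bibitem[Kat73]{Kat73} A. Katok. Ergodic perturbations of degenerate integrable Hamiltonian systems. \emph{Math. USSR Izv.} 7, 1973.

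\bibitem[KL00]{KL00} F. Kutzschebauch and F. Loose. Real analytic structures on a symplectic manifold. \emph{Proc. Amer. Math. Soc.} 128, 2000.

\bibitem[LRS22]{LRS22} F. Le Roux and S. Seyfaddini. The Anosov--Katok method and pseudo-rotations in symplectic dynamics. \emph{J. Fixed Point Theory Appl.} 24, 2022. arXiv:2010.06237.

\bibitem[NN57]{NN57} A. Newlander and L. Nirenberg. Complex analytic coordinates in almost complex manifolds. \emph{Ann. of Math.} 65, 1957.

\end{thebibliography}
\end{document}
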